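\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\NP}{\textsc{NP}}
\newcommand{\PSPACE}{\textsc{PSPACE}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Sig}{\Sigma}
\newcommand{\Del}{\Delta}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\al}{alph}

\begin{document}

\title[Equations in graph products and shortest solutions]{Equations in graph products of groups\\ and the length of shortest solutions}
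\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F70; Secondary 20F36, 68Q25}

\begin{abstract}
In 1998, Plandowski and Rytter showed that the satisfiability of word equations is in \NP, provided that solvable equations have solutions of singly exponential length. Membership in \NP\ has also been conjectured for equations in right-angled Artin and Coxeter groups, where the best published upper bound is polynomial space for each fixed group.

We prove both the length bound and membership in \NP\ for all these groups, even when the defining graph is part of the input. More generally, we show that having a Diophantine problem in \NP\ is preserved under graph products, again uniformly in the graph. The proof combines a new normal form for traces with a decomposition of an arbitrary solution into polynomially many ranges of scales. For free monoids the length bound remains open. We show that it would imply the same bound for all trace monoids, and that the existential theory of trace monoids is in \PSPACE\ uniformly in the graph.
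\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This section is informal. Precise definitions follow in Section~\ref{sec:prel}.

\subsection{Fifty Years of Upper Bounds}
Makanin proved that one can decide whether a system of equations has a solution, first in free monoids~\cite{Mak77} and then in free groups~\cite{Mak82}. His algorithms are far from efficient. The modern approach began with Plandowski and Rytter~\cite{PR}, who observed that a shortest solution can be compressed to a size polynomial in the input and in the logarithm of its length. Thus satisfiability in free monoids is in \NP\ if their following conjecture holds.

\begin{conj}\label{conj:PR}
There is a polynomial $p$ such that every solvable system of word equations of size $n$ has a solution of length at most $2^{p(n)}$.
\end{conj}

Compression has since led to \PSPACE\ algorithms for free monoids~\cite{Pla04,Jez} and for free groups~\cite{DGH}. Membership in \NP\ was shown for quadratic equations in free groups~\cite{KLMT} and for subclasses of quadratic word equations~\cite{DayManea,Yon}. The introduction of the recent paper by Diekert, Natterer, and Thumm~\cite{DNT} tells this story in more detail.

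Partial commutation entered with Matiyasevich~\cite{Mat}, who proved decidability for trace monoids. Diekert and Muscholl~\cite{DM} treated the groups
\[
  G(\Gam,I)=\Gam^*/\{ab=ba,\ c\bar c=1 \mid (a,b)\in I,\ c\in\Gam\},
\]
which include all right-angled Artin and Coxeter groups. Diekert and Lohrey~\cite{DL} then showed that decidability is preserved under graph products. For a fixed group $G(\Gam,I)$, the best published bound is nondeterministic space $n\log n$. It is due to Diekert, Je\.z, Kufleitner, and Thumm~\cite{DJKT}, who conjecture that satisfiability is \NP-complete. If the graph $(\Gam,I)$ belongs to the input, then to our knowledge the published space bounds are exponential, because the passage from traces to words has a cost exponential in the graph.

\subsection{Main Results}
Our first result proves the conjectured complexity of satisfiability in the groups $G(\Gam,I)$, in the strongest uniform sense. We allow \emph{alphabetic constraints}, which confine a variable to the subgroup generated by a given set of letters.

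\begin{thm}\label{thm:main1}
Consider inputs consisting of a graph $(\Gam,I)$ and a system of equations with alphabetic constraints over $G(\Gam,I)$.
\begin{enumerate}
\item There is a polynomial $p$ such that every solvable input of size $n$ has a solution of length at most $2^{p(n)}$.
\item Solvability is \NP-complete.
\end{enumerate}
\end{thm}

The system $X_0=a$, $X_{i+1}=X_iX_i$ shows that exponential length cannot be avoided. Our second result is a transfer theorem. The \emph{Diophantine problem} of a finitely generated group asks whether a given system of equations with constants is solvable.

\begin{thm}\label{thm:main2}
Fix finitely many finitely generated groups whose Diophantine problems are in \NP. Then the Diophantine problem for graph products of copies of these groups is in \NP, even if the graph is part of the input.
\end{thm}

This applies, for instance, to graph products of finite groups, abelian groups, and torsion-free hyperbolic groups; see Section~\ref{sec:appl}. For monoids we obtain the following.

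\begin{thm}\label{thm:main3}
Let the graph $(\Gam,I)$ be part of the input.
\begin{enumerate}
\item The existential theory of the trace monoid $M(\Gam,I)$ with involution is in \PSPACE.
\item If Conjecture~\ref{conj:PR} holds, then equations in $M(\Gam,I)$ that do not use the involution have singly exponential shortest solutions, and their solvability is in \NP.
\end{enumerate}
\end{thm}

We do not prove Conjecture~\ref{conj:PR} itself. Nor do our results on groups cover inequations, general recognizable constraints, or the finiteness problem, which is also part of the conjecture in~\cite{DJKT}.

The proofs have two ingredients. Section~\ref{sec:nf} gives a normal form for traces that respects the involution and turns a product of traces into polynomially many block moves. Normal forms respecting the involution originate in~\cite{DM}; the new point is the polynomial dependence on the graph. Our sorting keys are two-sided versions of vector clocks~\cite{Mattern}. Sections~\ref{sec:acyc} and~\ref{sec:short} show that a solvable word equation with alphabetic constraints has a short solution in the corresponding free product of cyclic groups. The bands and the elimination of variables used there go back to Makanin and to the Rips machine~\cite{BF}, and Lemma~\ref{lem:mono} is a discrete relative of Gaboriau's independent generators~\cite{Gab}. The reduction in Section~\ref{sec:gp} from graph products to $G(\Gam,I)$ follows the method of~\cite{DL}.

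\section{Preliminaries}\label{sec:prel}

\subsection{Words and Equations}
An \emph{alphabet} $\Sig$ is a finite set with an involution $a\mapsto\bar a$, which may have fixed points. The involution extends to $\Sig^*$ by $\overline{uv}=\bar v\bar u$, and we call $\bar u$ the \emph{inverse} of $u$. We put
\[
  F(\Sig)=\Sig^*/\{a\bar a=1\mid a\in\Sig\}.
\]
This is a free product of copies of $\Z$ and $\Z/2\Z$. In groups the involution is inversion, and all morphisms respect involutions.

Variables come in pairs $X\neq\bar X$, and an occurrence of $\bar X$ counts as an occurrence of $X$. A \emph{system} is a finite set of equations $U=V$ between words in letters and variables. An \emph{alphabetic constraint} for $X$ is a set $\Del_X$ of letters closed under the involution. It requires the value of $X$ to be a product of letters from $\Del_X$. The \emph{size} $n\geq2$ of a system is the number of letters and variables plus the total length of the equations. The \emph{length} of a solution is the maximal word length of the value of a variable. All constants hidden in $O(\cdot)$ are absolute.

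A system $\{U_i=V_i\}$ is equivalent, both in $\Sig^*$ and in $F(\Sig)$, to the single equation $U_1\#U_2\#\cdots=V_1\#V_2\#\cdots$, where $\#\neq\bar\#$ are new letters that the constraints exclude from all variables.

The \emph{exponent of periodicity} $\exp(w)$ is the largest $e$ such that $w$ has a factor $q^e$ with $q\neq1$. We need two published bounds. The first is a special case of a result by Diekert, Guti\'errez, and Hagenah on regular constraints~\cite[Prop.~7 of the arXiv version]{DGH}.

\begin{prop}\label{prop:exp}
If an equation $U=V$ of size $n$ with alphabetic constraints is solvable in $\Sig^*$, then it has a solution $\sigma$ with $\exp(\sigma(U))\leq 2^{n^{O(1)}}$.
\end{prop}

The second is due to Lysenok and Myasnikov~\cite{LM}; see also Kharlampovich and Vdovina~\cite{KV}.

\begin{prop}\label{prop:quad}
Consider an equation over a free group in which each of the $m$ variables occurs exactly twice and the constants have total length $c$. If it is solvable, then it has a solution of length $(m+c+2)^{O(1)}$.
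\end{prop}

\subsection{Traces and Graph Products}
Let $I$ be an irreflexive symmetric relation on an alphabet $\Gam$ with $(a,b)\in I\Leftrightarrow(\bar a,b)\in I$. The elements of $M(\Gam,I)=\Gam^*/\{ab=ba\mid(a,b)\in I\}$ are \emph{traces}; see~\cite{DR} for background. The \emph{color} of $a$ is $\{a,\bar a\}$. Two colors are \emph{independent} if their letters are related by $I$, and \emph{dependent} otherwise. Two sets of colors are independent if each color in one is independent of each color in the other.

The positions of a trace are partially ordered. The order is generated by $x<y$ whenever $x$ precedes $y$ and their colors are dependent. In particular, the positions of one color form a chain. A set of positions is \emph{convex} if it contains every position lying between two of its elements. A \emph{step} is a product of pairwise independent letters.

A trace is \emph{reduced} if it has no factor $a\bar a$. Every element of $G(\Gam,I)$ is represented by a unique reduced trace, which is a shortest representative and uses only letters that occur in every representative~\cite{DM}.

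The \emph{graph product} $\G$ of groups $G_i$ over a finite graph is their free product modulo the relations that $G_i$ and $G_j$ commute for adjacent $i,j$. Here we use traces over the possibly infinite set of all nontrivial elements of the $G_i$, and an element of $G_i$ has color $i$. Such a trace is \emph{reduced} if it has no factor consisting of two letters of the same color. Again, every element has a unique reduced representative~\cite{Green}. The following lemma is known~\cite{DM,DL}.

\begin{lem}\label{lem:cancel}
Let $x,y,z$ be reduced traces.
\begin{enumerate}
\item If $xy=z$ in $G(\Gam,I)$, then $x=pq$, $y=\bar qr$, and $z=pr$ for some traces $p,q,r$.
\item If $xy=z$ in $\G$, then $x=psq$, $y=\bar qtr$, and $z=pur$ for some traces $p,q,r$ and steps $s,t,u$ with the same set of colors such that $st=u$ in $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x=x'q$ and $y=\bar qy'$ with $q$ as long as possible. In (1), a factor $a\bar a$ of $x'y'$ would consist of a maximal position of $x'$ and a minimal position of $y'$. So $x'y'$ is reduced and equals $z$. In (2), consider the colors that occur both at a maximal position of $x'$ and at a minimal position of $y'$. Write $x'=ps$ and $y'=tr$, where $s$ and $t$ consist of these positions. Their colorwise product $u$ has no trivial component, by the choice of $q$. As before, $pur$ is reduced and equals $z$.
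\end{proof}

\subsection{Straight-Line Programs}
A \emph{straight-line program} (SLP) is a list of rules $Y\to1$, $Y\to a$, and $Y\to Y'Y''$, where $Y',Y''$ are earlier nonterminals or their inverses. Its size is the number of rules. Equality of words given by SLPs is decidable in polynomial time~\cite{Pla94}.

A \emph{point} of a word is one of its ends or a place between two letters. An occurrence of a factor \emph{touches} the points inside it and at its ends. The next lemma is the compression principle of~\cite{PR}; compare~\cite{KP}.

\begin{lem}\label{lem:slp}
Let $W$ be a word with $z$ distinguished points. Suppose that every factor of $W$, or its inverse, has an occurrence touching one of them. Then every factor of length at most $m$, where $m\geq2$, has an SLP of size $O(z\log^2m)$.
\end{lem}

\begin{proof}
The \emph{$i$-words} are the factors of length $2^i$ directly to the left and to the right of the distinguished points, truncated at the ends of $W$. Up to inversion, every factor of length at most $2^i$ is a suffix of an $i$-word followed by a prefix of an $i$-word. Every $(i+1)$-word is an $i$-word extended by such a factor.

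A prefix or suffix of a nonterminal of height $h$ is generated, with no greater height, by adding $O(h)$ rules. Hence passing from the $i$-words to the $(i+1)$-words raises the height by at most two and adds $O(z(i+1))$ rules. We stop at $i=\lceil\log_2m\rceil$ and extract the given factor in the same way.
\end{proof}

\section{A Symmetric Normal Form for Traces}\label{sec:nf}

In this section, $k$ is the number of colors of $M(\Gam,I)$. We fix a linear order on the colors.

\subsection{Keys}
Let $x$ be a position of a trace $t$, and let $c$ be a color. We denote by $\alpha_c(x)$ the number of positions $z\leq x$ of color $c$, and by $\beta_c(x)$ the number of positions $z\geq x$ of color $c$. The \emph{key} of $x$ is the vector
\[
  \kappa(x)=(\kappa_c(x))_c\in\Z^k,\qquad \kappa_c(x)=\alpha_c(x)-\beta_c(x).
\]
If $x<y$, then $\kappa_c(x)\leq\kappa_c(y)$ for all $c$, with strict inequality for the color of $x$. Hence positions with the same key form a step. We order keys lexicographically.

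\begin{defi}
The \emph{normal form} $\nf(t)$ is the sequence of these steps in increasing order of their keys. It is a word over the alphabet of nonempty steps.
\end{defi}

The product of the steps in $\nf(t)$ is $t$. The involution negates all keys, so
\begin{equation}\label{eq:sym}
  \nf(\bar t\,)=\overline{\nf(t)}.
\end{equation}

\begin{lem}\label{lem:det}
Let $U$ be an upward closed set of positions and $y\in U$. Then the set $\{z\notin U\mid z\leq y\}$ is determined by the set of colors of $\{z\in U\mid z\leq y\}$. The dual statement holds for downward closed sets.
\end{lem}

\begin{proof}
Call this set of colors $D$. If $z\notin U$ and $z\leq y$, then a chain of dependent positions from $z$ to $y$ enters $U$. So $z\leq z'$ for some $z'\notin U$ whose color depends on a color in $D$. Conversely, every such $z'$ is comparable with some $z''\in U$ satisfying $z''\leq y$. Since $U$ is upward closed, $z'<z''$.
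\end{proof}

\begin{lem}\label{lem:between}
Let $x_1<\dots<x_{2k}$ be positions with pairwise distinct values of $\kappa_c$. Then some position $z$ of color $c$ satisfies $x_1\leq z\leq x_{2k}$.
\end{lem}

\begin{proof}
Suppose not, and let $U=\{z\mid z\geq x_1\}$. Then all positions of color $c$ below some $x_j$ lie outside $U$. By Lemma~\ref{lem:det}, $\alpha_c(x_j)$ is determined by a nonempty set of colors that increases with $j$. So $\alpha_c$ changes at most $k-1$ times along the chain. Dually, the same holds for $\beta_c$. Hence $\kappa_c$ takes at most $2k-1$ values, a contradiction.
\end{proof}

The next lemma says that the normal form does not interleave disjoint convex sets very often.

\begin{lem}\label{lem:alt}
Let $K,K'$ be disjoint convex sets of positions. If $x_1,\dots,x_m\in K$ and $y_1,\dots,y_m\in K'$ satisfy
\[
  \kappa(x_1)\leq\kappa(y_1)<\kappa(x_2)\leq\kappa(y_2)<\dots<\kappa(x_m)\leq\kappa(y_m),
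\]
then $m\leq8k^4$.
\end{lem}

\begin{proof}
Suppose $m>8k^4$. After passing to more than $8k^2$ of the pairs, all $x_i$ have the same color, and so do all $y_i$. Then $x_1<x_2<\cdots$ and $y_1<y_2<\cdots$.

Let $c(i)$ be the first coordinate in which $\kappa(x_i)$ and $\kappa(x_{i+1})$ differ. The key $\kappa(y_i)$ agrees with both in all earlier coordinates, so it lies weakly between them in coordinate $c(i)$. Some color $c$ equals $c(i)$ for $8k$ indices $i_1<\dots<i_{8k}$. Put $\xi_j=\kappa_c(x_{i_j})$ and $\eta_j=\kappa_c(y_{i_j})$. Since $\kappa_c$ is monotone,
\[
  \xi_j\leq\eta_j\leq\xi_{j+1},\qquad \xi_j<\xi_{j+1},\qquad\text{and hence}\qquad \eta_j<\eta_{j+2}.
\]
Apply Lemma~\ref{lem:between} three times: to the $x_{i_j}$ with $1\leq j\leq2k$, to the $y_{i_j}$ with $j=2k,2k+2,\dots,6k-2$, and to the $x_{i_j}$ with $6k-1\leq j\leq8k-2$. By convexity, this yields positions $z_1\in K$, $z'\in K'$, and $z_2\in K$ of color $c$ with
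\[
  \kappa_c(z_1)\leq\xi_{2k}\leq\eta_{2k}\leq\kappa_c(z')\leq\eta_{6k-2}\leq\xi_{6k-1}\leq\kappa_c(z_2).
\]
As $\kappa_c$ is strictly increasing on the chain of color $c$, we get $z_1\leq z'\leq z_2$. Thus $z'\in K\cap K'$, a contradiction.
\end{proof}

\subsection{Products}
A \emph{block} is a new symbol equipped with a nonempty set of colors. For words $u',w'$ in steps and blocks we write $u'\equiv w'$ if, after expanding the steps into letters, they differ only by swaps of adjacent symbols with independent sets of colors. This is an equality of traces, so it can be checked in polynomial time.

\begin{prop}\label{prop:prod}
Let $uv=w$ in $M(\Gam,I)$. Then there are words $u',v',w'$ of length $O(k^9)$ in steps and blocks with $u'v'\equiv w'$, and a substitution of each block by a word of steps in its own colors, that turns $u',v',w'$ into $\nf(u),\nf(v),\nf(w)$.
\end{prop}

\begin{proof}
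Group the positions $y$ of $v$ according to the set of colors of $\{z\text{ in }v\mid z\leq y\}$. Group the positions $x$ of $u$ according to the set of colors of $\{z\text{ in }u\mid z\geq x\}$. We call the groups \emph{classes}. They are convex, and there are at most $2k^2$ of them, because the chain of each color meets at most $k$ classes in $u$ and at most $k$ in $v$.

By Lemma~\ref{lem:det}, the keys in $w$ and the keys in $u$ or $v$ differ on each class by a constant vector. So each class is divided into a sequence of \emph{layers} of equal key, and this sequence is the same in both traces that contain the class.

Let $t\in\{u,v,w\}$. A step of $\nf(t)$ is \emph{pure} if it lies in one class, and \emph{mixed} otherwise. Fix an ordered pair $(K,K')$ of distinct classes. Consider the mixed steps that meet both, and the places where a pure step in $K$ is directly followed by a pure step in $K'$. Together they give a sequence as in Lemma~\ref{lem:alt}, so there are at most $8k^4$ of them. Hence $\nf(t)$ consists of $O(k^8)$ mixed steps and $O(k^8)$ maximal \emph{runs} of pure steps from one class.

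Cut the sequence of layers of each class at both ends of every run and of every layer lying in a mixed step, in either of the two traces. This gives $O(k^9)$ parts in total. A part that lies inside a run in both traces becomes a block, equipped with the colors that occur in it. Every other part is a single layer. Replacing the former parts by their blocks in the three normal forms defines $u',v',w'$.

After expanding the remaining steps, both $u'v'$ and $w'$ list the same blocks and single positions. Each list refines to a linear extension of the order on $w$. If two entries appear in opposite orders, then no position of one is comparable with a position of the other, so their sets of colors are independent. Therefore $u'v'\equiv w'$.
\end{proof}

\subsection{From Trace Equations to Word Equations}
A system is \emph{triangular} if its equations have the forms $XY=Z$, $X=a$, and $X=1$, where $X,Y,Z$ are variables or their inverses. New variables for prefixes make any system triangular, with linear growth in size.

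\begin{defi}\label{def:scheme}
A \emph{scheme} for a triangular system $\cS$ over $(\Gam,I)$ is a system $\cW$ of the following kind. Its alphabet $\Sig\supseteq\Gam$ consists of nonempty steps. Its variables are those of $\cS$ and some blocks. It contains the equations $X=a$ and $X=1$ of $\cS$. For each equation $XY=Z$ of $\cS$ it contains equations $X=u'$, $Y=v'$, $Z=w'$ with $u'v'\equiv w'$. Each block is constrained to the steps in its own colors, and each variable of $\cS$ to the steps over the letters permitted for it in $\cS$.
\end{defi}

\begin{prop}\label{prop:scheme}
Let $\cS$ be a triangular system with alphabetic constraints of size $n$.
\begin{enumerate}
\item Every solution of a scheme in $\Sig^*$, respectively in $F(\Sig)$, yields a solution of $\cS$ in $M(\Gam,I)$, respectively in $G(\Gam,I)$, that is at most $k$ times as long.
\item If $\cS$ has a solution of length $\ell$ in $M(\Gam,I)$, then some scheme of size $n^{O(1)}$ has a solution of length at most $\ell$ in $\Sig^*$.
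\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply the morphism that expands steps into letters. The constraints ensure that symbols with independent colors receive commuting values. So $u'v'\equiv w'$ implies $XY=Z$.

For (2), assign to each variable the normal form of its value, which is consistent by~\eqref{eq:sym}. Apply Proposition~\ref{prop:prod} to each equation $XY=Z$, with separate blocks. Let $\Sig$ consist of $\Gam$, the steps that occur in the resulting equations, and their inverses. Erasing all other steps from the values gives a solution in $\Sig^*$.
\end{proof}

\section{Acyclic Solutions}\label{sec:acyc}

Let $\sigma$ be a solution in $A^*$ of a system without constraints. We associate a graph with $\sigma$. Its vertices are the positions in the values of the variables, shared between $X$ and $\bar X$, together with one vertex for each \emph{occurrence} of a letter in the equations. For each equation $U=V$, every position of $\sigma(U)=\sigma(V)$ is an edge. It joins the vertex that supplies this position in $U$ to the vertex that supplies it in $V$. We call $\sigma$ \emph{acyclic} if this graph is a forest. Loops and double edges count as cycles.

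\begin{prop}\label{prop:forest}
Consider a system with $m$ occurrences of variables and $c$ occurrences of letters. If it has an acyclic solution in $A^*$, then it has a solution of length $(m+c+2)^{O(m)}$ in $F(A)$.
\end{prop}

\begin{proof}
As long as some variable occurs exactly once, delete the equation that contains it. Any group solution of the remaining system extends to the deleted equations. Indeed, give the value $1$ to the variables that have disappeared without being chosen, and solve for the chosen ones in reverse order. This multiplies the length bound by at most $(m+c+2)^m$.

The graph of the remaining system is still a forest. The degree of a position of a variable is the number of occurrences of that variable, which is now at least two. So there are at most $c$ leaves. In a forest, the degrees that are at least three sum to at most three times the number of leaves. Hence, if we substitute the given values for all variables that occur at least three times, there are at most $4c$ occurrences of letters.

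Now every variable occurs exactly twice, and the graph is a disjoint union of paths. Give each path its own new letter $b\neq\bar b$, and relabel its vertices by $b$ or $\bar b$ consistently along the path. We obtain a solvable quadratic system over a free group. Sending the new letters back to the old ones maps its solutions to solutions in $F(A)$.

Finally, if a variable occurs in two different equations, we solve one of them for it and substitute into the other. This preserves being quadratic and does not increase the total length. We end with quadratic equations in disjoint sets of variables, and Proposition~\ref{prop:quad} applies to each. Undoing the substitutions costs a factor $(m+c+2)^{O(m)}$.
\end{proof}

This is the only place in the proof of the length bound where inverses in the group are essential.

\section{Short Solutions in Free Products}\label{sec:short}

The aim of this section is the following theorem.

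\begin{thm}\label{thm:free}
If a system of size $n$ with alphabetic constraints is solvable in $\Sig^*$, then it has a solution of length $2^{n^{O(1)}}$ in $F(\Sig)$ that satisfies the constraints.
\end{thm}

We may assume that there is a single equation $U=V$. By Proposition~\ref{prop:exp}, we fix a solution $\sigma$ such that $w=\sigma(U)$ satisfies $\exp(w)\leq E$, where $E=2^{n^{O(1)}}$. Two occurrences of a factor of length $\ell$ at distance $\delta>0$ produce a power with exponent greater than $\ell/\delta$. Hence:
\begin{equation}\label{eq:apart}
  \text{distinct occurrences in $w$ of a factor of length $\ell$ are more than $\ell/E$ apart.}
\end{equation}

We assume nothing about $N=|w|$ except that $N\geq2$. The plan is to divide the scales between $1$ and $N$ into polynomially many ranges. A narrow range can be kept as it is. A wide range is described by a small system with an acyclic solution, which we solve anew by Proposition~\ref{prop:forest}.

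\subsection{Bands and Rays}\label{sec:bands}
We write $w$ along the real interval $[0,N]$. All intervals have integer endpoints, and the unit intervals are called \emph{cells}. An oriented interval $J$ carries a word $w(J)$, and reversing $J$ inverts this word. Each occurrence of a letter or a variable in $U$ or $V$ covers an interval, whose endpoints we call \emph{corners}. The cells covered by letters are the \emph{constant cells}.

For each variable with a nonempty value, choose one occurrence. Every other occurrence gives a translation or reflection $\phi$, from the chosen interval onto the other one, such that $w(\phi J)=w(J)$ for all subintervals $J$. These at most $n$ maps are the \emph{bands}. An \emph{edge} is a pair $(\phi,C)$, where $C$ is a cell in the domain of $\phi$. It joins $C$ and $\phi C$, and paths may use it in either direction.

A cell is \emph{anchored} if a path joins it to a constant cell. We let $\al(J)$ be the set of letters on the anchored cells of $J$, together with their inverses. Bands preserve $\al$.

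Every band has two \emph{ends}. Choose distinct numbers $\varepsilon_s\in(0,1)$ for all ends $s$ of all bands. For an edge $e$ and an end $s$ of its band, let $d_s(e)$ be the number of cells between $e$ and $s$. The \emph{priority} of $e$ is
\[
  \pr(e)=\min_s\,(d_s(e)+\varepsilon_s),
\]
and its \emph{depth} is $\lfloor\pr(e)\rfloor=\min_sd_s(e)$. Distinct edges have distinct priorities. The edges for which the minimum is attained at $s$ form the \emph{ray} of $s$, an initial segment of the band as seen from $s$. We also view a set of consecutive edges as an interval in the domain of their band.

A path whose edges have depth at least $j$ can be \emph{slid} by $j$ cells in either direction: we move its first cell and apply the same bands. This lowers each priority by at most $j$.

\begin{defi}
An edge $(\phi,C)$ is \emph{closing} if $C$ and $\phi C$ are joined by a possibly empty path of edges of higher priority. It is \emph{redundant} if there is such a path that transports the orientation of $C$ in the same way as $\phi$.
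\end{defi}

\begin{lem}\label{lem:mono}
If $e$ is closing, then all edges of lower priority on its ray are redundant.
\end{lem}

\begin{proof}
Let $e=(\phi,C)$, and let $\psi$ be the isometry obtained by composing the bands along a path from $C$ to $\phi C$ of higher priority. Let $e_j=(\phi,C_j)$ be the edge $j\geq1$ cells closer to the end, and let $e_{-j}=(\phi,C_{-j})$ be the edge $j$ cells away in the other direction. Sliding gives paths from $C_{\pm j}$ to $\psi C_{\pm j}$ whose priorities exceed $\pr(e)-j=\pr(e_j)$.

If $\psi=\phi$, we are done. Otherwise $\phi^{-1}\psi$ is the reflection in the midpoint of $C$. Then there is a path
\[
  C_j\longrightarrow\psi C_j=\phi C_{-j}\longrightarrow C_{-j}\longrightarrow\psi C_{-j}=\phi C_j,
\]
which composes to $\psi\phi^{-1}\psi=\phi$. Its middle edge $e_{-j}$ has priority at least $\pr(e_j)$, and strictly higher because $e_{-j}\neq e_j$.
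\end{proof}

Let $r_s$ be one more than the greatest depth of a closing edge on the ray of $s$, or $0$ if there is none. On this ray, the edges of depth at least $r_s$ are not closing, and those of depth less than $r_s-1$ are redundant.

\subsection{Levels}\label{sec:levels}
For $a\in\Sig$, an \emph{$a$-gap} is a maximal nonempty interval $J$ with $a\notin\al(J)$. The \emph{critical numbers} are the numbers $r_s$ and the lengths of the $a$-gaps for all $a$.

\begin{lem}\label{lem:crit}
There are $O(n^2)$ critical numbers.
\end{lem}

\begin{proof}
Extend an $a$-gap that contains neither $0$ nor $N$ by its two neighboring cells, which are anchored. Move the extended interval along a path from one of these cells to a constant cell, for as long as it fits into the bands. Every image is an extended $a$-gap of the same length, and the last one contains a corner. Each corner lies in at most three extended $a$-gaps. So the $a$-gaps have $O(n)$ different lengths.
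\end{proof}

Put $H=2E+2$. The \emph{levels} are $1$, $N$, and the positive numbers among $r$ and $\lfloor r/H\rfloor$ for critical $r$. There are $O(n^2)$ levels. A pair $L'<L$ of consecutive levels is \emph{clean} if there is no critical number $r$ with $L'<r<HL$. If there is such an $r$, then $r\geq L$ and $\lfloor r/H\rfloor\leq L'$. Hence:
\begin{equation}\label{eq:narrow}
  \text{if the pair $L'<L$ is not clean, then $L<2HL'$.}
\end{equation}

An edge is \emph{$L$-deep} if its depth is at least $L$. The remaining edges of a ray form its \emph{$L$-zone}. For a pair $L'<L$, the edges of a ray whose depth lies in $[L',L)$ form its \emph{stretch}.

Now fix a clean pair. A ray is \emph{active} if $r_s\leq L'$, and \emph{passive} if $r_s\geq HL$. The stretch of an active ray has no closing edge. The next lemma shows that the stretches of passive rays can be bypassed with little use of the active ones.

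\begin{lem}\label{lem:passive}
Let $J$ be the stretch of a passive ray of the band $\phi$. There is a chain of oriented intervals $J=J_0,J_1,\dots,J_m=\phi J$, each obtained from the previous one by a band or its inverse, with the following properties.
\begin{enumerate}
\item Every edge used is $L$-deep or lies in the stretch of an active ray.
\item At most $8n$ of the $m$ moves use an edge that is not $L$-deep.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D=2EL$, so that $D+L\leq HL-1$. The edge $e=(\phi,C)$ of depth $D$ on the given ray is redundant. Replace redundant edges repeatedly by paths of higher priority. We obtain a path from the oriented cell $C$ to $\phi C$ that consists of non-redundant edges of priority greater than $\pr(e)$. We may assume that it visits no oriented cell twice.

Slide this path towards the end of the ray by $j=1,\dots,D$ cells. After sliding by $j$, all depths are at least $D-j$. The slid paths together form a chain of pairwise distinct oriented intervals $B_0,\dots,B_m$ of length $D$, all carrying the same word. Here $B_0$ is the $D$-zone of the ray and $B_m=\phi B_0$. Let $J_i\subseteq B_i$ correspond to $J\subseteq B_0$. The edges used between the $J_i$ have depth at least $L'$.

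Suppose that one of them has depth less than $L$ and lies on the ray of $s$. Before sliding, it was a non-redundant edge $f$ with $d_s(f)<L+D\leq HL-1$. If the ray of $s$ were passive, it would contain $f$, and $f$ would be redundant. So this ray is active, which proves (1).

In this situation, one of the two intervals of the move lies within the first $2L$ cells of the domain of the band, counted from $s$. By~\eqref{eq:apart}, two equally oriented intervals $B_i$ are more than $D/E=2L$ apart. So these $2L$ cells contain at most two of the $J_i$, which take part in at most four moves. There are at most $2n$ ends, and (2) follows.
\end{proof}

Choose one such chain for every passive ray. We call the intervals of the moves counted in (2) \emph{exceptional}. Cut the stretch of every active ray at all endpoints of exceptional intervals, and at all endpoints of $a$-gaps of length at least $HL$, for all $a$. The resulting intervals are the \emph{pieces}. A stretch is shorter than $L$, so it contains at most two endpoints of such gaps for each $a$. Thus there are $O(n^3)$ pieces.

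If $J$ is a subinterval of a piece $P$, then
\begin{equation}\label{eq:homog}
  |J|>L'\quad\text{implies}\quad\al(J)=\al(P).
\end{equation}
Indeed, if $a\in\al(P)\setminus\al(J)$, then $J$ lies in an $a$-gap that is longer than $L'$, hence of length at least $HL$. This gap would have an endpoint in the interior of $P$.

\subsection{The Alphabet of a Level}
We define one set $Z$ of \emph{marks} for all levels. It consists of
\begin{itemize}
\item all corners;
\item for every level $L$, the endpoints of all $L$-zones and of their images under their bands;
\item for every clean pair, the endpoints of all exceptional intervals, of all pieces, and of the images of the pieces under their bands.
\end{itemize}
We have $|Z|=n^{O(1)}$.

For a level $L$, let $\phi_L$ be the restriction of $\phi$ to the union of its $L$-deep cells. The endpoints of its domain and range are marks. An \emph{$L$-cut} is a point that can be reached from a mark by the maps $\phi_L^{\pm1}$. An \emph{$L$-segment} is an interval between consecutive $L$-cuts. The maps $\phi_L^{\pm1}$ send $L$-segments to $L$-segments and so generate an equivalence relation on oriented $L$-segments. Its classes form an alphabet $A_L$, whose involution is reversal.

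Every letter $x\in A_L$ has a well-defined \emph{width}, namely the length of its segments, and a well-defined set $\al(x)$. An oriented interval $J$ between $L$-cuts spells a word $[J]_L\in A_L^*$. For levels $L'<L$, every $L$-cut is an $L'$-cut, and there is a morphism
\[
  \tau:A_L^*\to A_{L'}^*\qquad\text{with}\qquad\tau([J]_L)=[J]_{L'}.
\]

\begin{lem}\label{lem:letters}
If $J$ is an interval between $L$-cuts, then $[J]_L$ has at most $|Z|(3+E|J|/L)$ letters. If this bound is $2^{n^{O(1)}}$, then $[J]_L$ has an SLP of size $n^{O(1)}$.
\end{lem}

\begin{proof}
A map $\phi_L$ preserves, up to inversion, the word on the neighborhood of radius $L$ of each point in its domain. So the neighborhood of an $L$-cut that is not a mark carries one of $2|Z|$ words of length $2L$. By~\eqref{eq:apart}, each of these words accounts for at most $1+E|J|/2L$ cuts in $J$. This gives the first claim.

For the second, take any interval between $L$-cuts. Some sequence of maps $\phi_L^{\pm1}$ moves one of its endpoints to a mark. Apply these maps to the whole interval for as long as it fits into their domains. The last image contains a mark and spells the same word. So Lemma~\ref{lem:slp} applies to the word spelled by $[0,N]$, with the marks as distinguished points.
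\end{proof}

\subsection{Passing Between Levels}

\begin{defi}
An \emph{$L$-solution} is a morphism $h:A_L^*\to F(\Sig)$ such that
\begin{enumerate}
\item[(S1)] $h(x)\in F(\al(x))$ for all $x\in A_L$;
\item[(S2)] $h([C]_L)=w(C)$ for every constant cell $C$;
\item[(S3)] $h([J]_L)=h([\phi J]_L)$ whenever $J$ is the $L$-zone of a ray of $\phi$.
\end{enumerate}
\end{defi}

The domain of a band consists of its two $L$-zones and its $L$-deep part, which spells the same word as its image. So an $L$-solution gives the same value to all occurrences of a variable, up to the appropriate inversion. These values solve $U=V$ in $F(\Sig)$, since both sides evaluate to $h([\,[0,N]\,]_L)$. By (S1), they satisfy the constraints.

\begin{lem}\label{lem:step}
Let $L'<L$ be consecutive levels. There is a morphism $\theta:A_L^*\to F(A_{L'})$, whose values on letters have length $2^{n^{O(1)}}$, such that
\begin{enumerate}
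\item[(T1)] $\theta(x)$ is a product of letters $y$ with $\al(y)\subseteq\al(x)$;
\item[(T2)] $\theta(x)=\tau(x)$ if $x$ has width at most $L'$;
\item[(T3)] $\theta([J]_L)=\theta([\phi J]_L)$ whenever $J$ is the stretch of a ray of $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
If the pair is not clean, put $\theta(x)=\tau(x)$ for letters of width at most $L$, and $\theta(x)=1$ for the others. Then (T1) and (T2) are clear, and (T3) holds because stretches are $L'$-deep. The length bound follows from~\eqref{eq:narrow} and Lemma~\ref{lem:letters}. From now on, let the pair be clean.

\medskip\noindent\emph{Reduction to pieces.}
We claim that (T3) follows from
\begin{equation}\label{eq:pieces}
  \theta([P]_L)=\theta([\phi P]_L)\qquad\text{for every piece $P$, where $\phi$ is its band.}
\end{equation}
For active rays this is clear. For a passive ray, follow the chain of Lemma~\ref{lem:passive}. A move that uses only $L$-deep edges maps $L$-cuts to $L$-cuts and preserves the spelled word. In any other move, the interval in the domain of the band is exceptional. So it is a concatenation of pieces and at most one $L$-deep interval, all delimited by marks. By~\eqref{eq:pieces}, the move preserves the image under $\theta$. This proves the claim.

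\medskip\noindent\emph{The systems $\cT_\Del$.}
For each set $\Del$ of the form $\al(P)$, consider the equations $[P]_L=[\phi P]_L$ for all pieces $P$ with $\al(P)=\Del$. By Lemma~\ref{lem:letters}, their sides have SLPs of size $n^{O(1)}$ over $A_L$. Introduce a variable for every nonterminal and an equation for every rule. Express each of the equations above as an equality of two nonterminals. Then treat the letters $x\in A_L$ that occur as follows.
\begin{itemize}
\item If $x$ has width at most $L'$, replace it by the constant word $\tau(x)$.
\item If $x$ has greater width and $x\neq\bar x$, regard $x$ as a variable.
\item If $x$ has greater width and $x=\bar x$, then $\tau(x)=p\,y\,\bar p$, where $y=\bar y$ is a letter or empty. Replace $x$ by $Xy\bar X$ with a new variable $X$.
\end{itemize}
Call the resulting system $\cT_\Del$. It is a system over $A^\Del=\{y\in A_{L'}\mid\al(y)\subseteq\Del\}$. It has $n^{O(1)}$ occurrences of variables and, by Lemma~\ref{lem:letters}, at most $2^{n^{O(1)}}$ occurrences of letters. Pieces are $L'$-deep, so $\tau$ provides a solution in $(A^\Del)^*$.

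\medskip\noindent\emph{This solution is acyclic.}
Consider first the following graph $G_0$. Its vertices are the positions of the words $\tau(x)$ for $x\in A_L$, where each position of $\tau(x)$ is identified with the mirrored position of $\tau(\bar x)$. Every $L'$-segment represents a vertex. Two segments represent the same vertex only if a composition of maps $\phi_L^{\pm1}$ sends one onto the other. For every $L'$-segment $Q$ in a piece of a band $\phi$, the graph $G_0$ has an edge between the vertices of $Q$ and $\phi Q$.

Suppose that $G_0$ has a cycle. Take an end cell of one of its segments and follow it around the cycle, using $L$-deep edges to pass between representatives of a vertex. The cell returns either to itself or to the other end cell of the segment. In the second case, go around once more, now using the mirrored cell in every segment. We obtain a closed walk in the graph of cells. It consists of $L$-deep edges and of at least one edge from an active stretch, and it uses no edge of the latter kind twice. Its edge of lowest priority is therefore a closing edge in an active stretch, which is impossible. So $G_0$ is a forest.

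Now consider the graph of our solution, for the moment without replacing letters by constants. The SLP rules join each position of a nonterminal to exactly one position of an earlier symbol. These edges form trees, each containing exactly one vertex of $G_0$. Contracting them gives a subgraph of $G_0$, so the graph is a forest. Passing to constants only splits vertices into leaves. Hence the solution is acyclic.

\medskip\noindent\emph{Definition of $\theta$.}
By Proposition~\ref{prop:forest}, each $\cT_\Del$ has a solution of length $2^{n^{O(1)}}$ in $F(A^\Del)$. By~\eqref{eq:homog}, a letter $x$ of width greater than $L'$ occurs in the equations defining $\cT_\Del$ only if $\al(x)=\Del$. In this case, let $\theta(x)$ be its value in that solution. For $x=\bar x$ this value is a conjugate of $y$, so it is its own inverse. Send all other letters of width greater than $L'$ to $1$, and define $\theta$ on the remaining letters by (T2). Then (T1) and~\eqref{eq:pieces} hold.
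\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
There is a $1$-solution whose values have length at most one. Send a letter of $A_1$ to the letter of $w$ that it carries if its segments are single anchored cells, and to $1$ otherwise.

Let $L'<L$ be consecutive levels, let $h'$ be an $L'$-solution, and let $\theta$ be as in Lemma~\ref{lem:step}. Then $h=h'\theta$ is an $L$-solution. Indeed, (S1) follows from (T1), and (S2) follows from (T2). For (S3), split an $L$-zone into the $L'$-zone and the stretch. The $L'$-zone and its image are spelled by letters of width at most $L'$, so (T2) and (S3) for $h'$ apply to them. The stretch is covered by (T3).

Each of the $O(n^2)$ passages multiplies the lengths by $2^{n^{O(1)}}$. So we reach an $N$-solution whose values on letters have length $2^{n^{O(1)}}$. There are no $N$-deep edges, so every occurrence of a variable is spelled by at most $|Z|$ letters of $A_N$. The theorem follows.
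\end{proof}

\section{Graph Products}\label{sec:gp}

We first record the certificate that turns length bounds into \NP\ algorithms. The argument is that of~\cite{PR}.

\begin{lem}\label{lem:cert}
If a system of size $n$ with alphabetic constraints has a solution of length $2^{n^{O(1)}}$ in $\Sig^*$, then it has a solution in $\Sig^*$ given by SLPs of size $n^{O(1)}$.
\end{lem}

\begin{proof}
Pass to a single equation and use the notation of Section~\ref{sec:bands}. Erasing all cells that are not anchored gives a solution in which every cell is anchored. Move any nonempty factor along a path from one of its cells to a constant cell, for as long as it fits into the bands. The last image touches a corner. Now apply Lemma~\ref{lem:slp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Make the given system triangular. Replace each equation $XY=Z$ by
\[
  X=PQ,\qquad Y=\bar QR,\qquad Z=PR
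\]
with new variables, and call the result $\cS$. Every solution of $\cS$ in $G(\Gam,I)$ solves the original system. Conversely, by Lemma~\ref{lem:cancel}(1), a solution of the original system of length $\ell$ gives a solution of $\cS$ in the \emph{monoid} $M(\Gam,I)$, of length $O(n(\ell+1))$.

Suppose that the system is solvable. By Proposition~\ref{prop:scheme}(2), some scheme of size $n^{O(1)}$ for $\cS$ is solvable in $\Sig^*$. By Theorem~\ref{thm:free}, this scheme has a solution of length $2^{n^{O(1)}}$ in $F(\Sig)$. Proposition~\ref{prop:scheme}(1) now proves the first assertion.

Next, start again from this short solution. It gives a solution of $\cS$ in $M(\Gam,I)$ of length $2^{n^{O(1)}}$. So some scheme of size $n^{O(1)}$ has a solution of that length in $\Sig^*$. By Lemma~\ref{lem:cert}, it has one given by SLPs of size $n^{O(1)}$.

The algorithm guesses the scheme and the SLPs. In polynomial time it checks Definition~\ref{def:scheme}, the constraints, and the word equations. It is sound by Proposition~\ref{prop:scheme}(1). Finally, \NP-hardness already holds for quadratic equations in the free group of rank two~\cite{KLMT}.
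\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\G$ be the given graph product of groups $G_i$. We may assume that the system consists of equations $XY=Z$, $X=1$, and $X=g$, where $g$ is a nontrivial generator of some $G_i$.

The algorithm guesses an alphabet $\Gam$ of polynomial size and assigns a vertex of the graph to each pair $\{a,\bar a\}$. Two letters are independent if their vertices are adjacent. For each constant $g\in G_i$ it guesses a letter $a_g$ at vertex $i$. For each equation $XY=Z$ it guesses steps $s,t,u$ over $\Gam$ that use the same set of vertices. We write $s_i,t_i,u_i$ for their letters at vertex $i$. The algorithm then verifies two conditions.
\begin{enumerate}
\item For each vertex $i$, regard the letters at $i$ as unknowns in $G_i$. The system of all equations $a\bar a=1$, $a_g=g$, and $s_it_i=u_i$ at $i$ is solvable in $G_i$.
\item The system obtained by replacing $X=g$ with $X=a_g$, and $XY=Z$ with
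\[
  X=PsQ,\qquad Y=\bar QtR,\qquad Z=PuR,
\]
is solvable in $G(\Gam,I)$.
\end{enumerate}
The first condition is in \NP\ by hypothesis. The second is in \NP\ by Theorem~\ref{thm:main1}.

If both hold, then the solutions in (1) define a homomorphism $G(\Gam,I)\to\G$ that sends $a_g$ to $g$ and identifies $st$ with $u$. It maps the solution in (2) to a solution in $\G$.

Conversely, represent a solution in $\G$ by reduced traces and apply Lemma~\ref{lem:cancel}(2) to every equation $XY=Z$. Let $\Gam$ consist of the constants, the letters of the resulting steps $s,t,u$, and their inverses. Then (1) holds with the actual group elements. Erasing all letters outside $\Gam$ is a morphism of trace monoids with involution, and it produces a solution for (2).
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Right-Angled Artin and Coxeter Groups}
A non-abelian right-angled Artin group retracts onto a free group of rank two. A system with constants in a retract is solvable in the group if and only if it is solvable in the retract. In free abelian groups, solving equations is linear algebra over $\Z$. With~\cite{KLMT} and Theorem~\ref{thm:main1}, this gives a dichotomy.

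\begin{cor}
The Diophantine problem of a finitely generated right-angled Artin group is solvable in polynomial time if the group is abelian, and it is \NP-complete otherwise. For every finitely generated right-angled Coxeter group it is in \NP.
\end{cor}

\subsection{Hyperbolic Vertex Groups}
Let $G$ be a torsion-free hyperbolic group with a finite symmetric generating set $S$. We use the canonical representatives of Rips and Sela~\cite[Thm.~4.2]{RS}, in the form described in~\cite{CE}. Every solution of a triangular system of size $n$ is represented by uniformly quasigeodesic words such that each equation $XY=Z$ lifts to equations
\[
  X=Pc_1Q,\qquad Y=\bar Qc_2R,\qquad Z=Pc_3R
\]
in the free group on $S$. Here the $c_j$ are words of length at most a constant times $n$, the constant depends only on $G$ and $S$, and $c_1c_2=c_3$ in $G$.

The representatives of generators have bounded length. We guess them and the $c_j$, check the required identities in $G$ with Dehn's algorithm, and apply Theorem~\ref{thm:main1}. So $G$ satisfies the hypothesis of Theorem~\ref{thm:main2}. Finite groups and finitely generated abelian groups clearly satisfy it, too.

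\begin{cor}
The Diophantine problem is in \NP\ for every graph product of finitely many groups, each of which is finite, finitely generated abelian, or torsion-free hyperbolic.
\end{cor}

\subsection{Positive Sentences}
Let $F$ be a non-abelian free group of finite rank, and let $\Phi$ be built from equations with constants by conjunction and disjunction. By Merzlyakov's theorem~\cite{Mer,Mak84}, the sentence $\forall x_1\exists y_1\cdots\forall x_m\exists y_m\,\Phi$ holds in $F$ if and only if $\Phi$ has a solution in $F*\langle x_1,\dots,x_m\rangle$ with $y_i\in F*\langle x_1,\dots,x_i\rangle$ for all $i$, where the $x_i$ are new free generators. These conditions are alphabetic constraints over an alphabet that grows with the input. After guessing which equations of $\Phi$ hold, Theorem~\ref{thm:main1} applies.

\begin{cor}
The positive theory of a non-abelian free group of finite rank is \NP-complete, with no restriction on quantifier alternation.
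\end{cor}

\subsection{Trace Monoids}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
For (1), guess which equations of the formula hold and which fail. Two traces $X,Y$ differ if and only if, possibly after exchanging them, $X=ZaX'$ and $Y=ZY'$, where the letter $a$ is not minimal in $Y'$. The latter means that $Y'=Y_1$ or $Y'=Y_1bY_2$, where $Y_1$ uses only letters independent of $a$, and $b\neq a$ depends on $a$. So further guesses leave a system with alphabetic constraints, which we make triangular.

By Proposition~\ref{prop:scheme}, this system is solvable if and only if some scheme of polynomial size is solvable in $\Sig^*$. Word equations with involution and regular constraints are decidable in \PSPACE~\cite{DGH}, and (1) follows.

For (2), equip $\Gam$ with the identity involution. The schemes then contain no inverted variables. We repeat Section~\ref{sec:short} with free monoids in place of the groups $F(\Sig)$ and $F(A_{L'})$. All bands are translations. So we may discard the segments oriented backwards, and no inverses arise in the SLPs or in the systems $\cT_\Del$.

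The group structure was used only to solve $\cT_\Del$ by Proposition~\ref{prop:forest}. By Lemma~\ref{lem:letters} at level $L'$, the constant words $\tau(x)$ in $\cT_\Del$ have SLPs of size $n^{O(1)}$. Hence $\cT_\Del$ is equivalent to a solvable system of ordinary word equations of size $n^{O(1)}$, without constraints. Conjecture~\ref{conj:PR} gives a solution of length $2^{n^{O(1)}}$, from which we may erase all letters outside $A^\Del$. The rest of the argument is unchanged.

So every solvable scheme has a solution of singly exponential length in $\Sig^*$. The length bound in $M(\Gam,I)$ follows from Proposition~\ref{prop:scheme}, and membership in \NP\ follows from Lemma~\ref{lem:cert}.
\end{proof}

\end{document}
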